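\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\err}{Err}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Med}{Med}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\epsilon}

\title{Sample-Optimal Fourier Sampling Without Filters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Indyk and Kapralov showed that $\ell_2/\ell_2$ sparse recovery of a $d$-dimensional signal of length $N$ is possible from $d^{O(d)}\frac1\e k\log N$ Fourier samples in $O(N\log^3N)$ time. We give a short, self-contained proof of this result, using an algorithm that samples uniformly at random. The proof needs no filters, hashing or matrix concentration, and its only tail estimates are Markov's inequality and the union bound. It also removes the factor $d^{O(d)}$, so that $O(\frac1\e k\log N)$ samples suffice in every dimension.
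\end{abstract}

\section{Introduction}

Many signals are observed through their Discrete Fourier Transform, one coefficient at a time. In applications such as medical imaging each observation is expensive, while the signal itself is close to sparse. One would therefore like to reconstruct it from as few Fourier samples as possible. Two lines of work address this question.
\begin{itemize}
\item \emph{Compressive sensing} takes uniformly random samples. The usual analysis shows that they nearly preserve the norm of every sparse vector, which is known as the restricted isometry property \cite{CT,RV,BIK}.
\item \emph{Sparse Fourier Transform} algorithms typically take structured samples. They permute the signal and apply a filter, which has the effect of hashing its coordinates into buckets \cite{GMS,HIKP,IK,K16,K17}.
\end{itemize}
We consider the $\ell_2/\ell_2$ form of the problem. Given samples of the $d$-dimensional transform $\hat x$ of a signal $x\in\C^N$, the algorithm must output $\chi$ with
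\begin{equation}\label{eq:l2l2}
\|x-\chi\|_2\le(1+O(\e))\err_k(x),\qquad\text{where }\err_k(x)=\min_{k\text{-sparse }y}\|x-y\|_2 .
\end{equation}
Figure~\ref{fig:bounds} lists the results closest to ours.

\begin{figure}[h]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Time & Samples & Main tools\\
\hline\hline
\cite{IK} & $O(N\log^3N)$ & $d^{O(d)}k\log N$ & filters, hashing\\
\cite{K16} & $O_d(k\log^{d+3}N)$ & $O_d(k\log N\log\log N)$ & filters, hashing\\
\cite{K17}, $d=1$ & $k\log^{O(1)}N$ & $O(k\log N)$ & filters, hashing\\
\cite{NSW} & $O(N\log^3N\log k)$ & $O(k\log k\log N)$ & rounding to random grids\\
\cite{CL} & $(k\log N)^{O(1)}$ & $O(k\log k\log N)$ & tree search, matrix Chernoff\\
Theorem~\ref{thm:main} & $O(N\log^3N)$ & $O(k\log N)$ & averages and medians\\
\hline
\cite{DIPW} & & $\Omega(k\log(N/k))$ & (non-adaptive lower bound)\\
\hline
\end{tabular}
\caption{Sparse recovery from Fourier samples, for constant $\e$.}\label{fig:bounds}
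\end{figure}

The first row is the main theorem of Indyk and Kapralov \cite[Theorem 6.3]{IK}. It assumes that $\err_k(x)$ is known up to a constant factor and that the signal-to-noise ratio is polynomial. It then achieves \eqref{eq:l2l2}, with polynomially small failure probability, from $d^{O(d)}\frac1\e k\log N$ non-adaptive samples. Its proof requires decay estimates for powers of the Dirichlet kernel, a collision bound for random invertible matrices modulo a power of two, a bound on the noise in each bucket, and an isolation property for the large coordinates at every distance scale. The filter-based algorithms of \cite{K16,K17} build on this machinery. Those of \cite{NSW,CL} avoid it but lose a factor of $\log k$.

\paragraph{Our results} We prove the guarantee of \cite{IK} without this machinery. The algorithm is a different one, but the assumptions, running time, failure probability and dependence on $\e$ are the same, and the samples are still non-adaptive. Apart from the FFT, we use only two facts about the Fourier transform: the inversion formula and Parseval's identity. The dimension therefore plays no role, and the sample complexity becomes $O(\frac1\e k\log N)$ for all $d$. To our knowledge this bound is new when $d$ is unbounded.

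\paragraph{Our techniques} Let $z$ be the current approximation to $x$. A median of averages estimates every coordinate of $x-z$ to within $\nu$ from about $(\|x-z\|_2^2/\nu^2)\log N$ fresh random samples. We apply it for $O(\log N)$ geometrically decreasing thresholds $\nu$. A single threshold can cost $k\log N$ samples, so this seems to lose a logarithm. Suppose, however, that the coordinates already found were known exactly. Then the residual would consist of the coordinates of size $O(\nu)$. Each coordinate would contribute a geometric series with bounded sum to $\sum_\nu\|x-z\|_2^2/\nu^2$, and all the thresholds \emph{together} would cost $O(k\log N)$.

It remains to learn the values of the coordinates already found, and to tell when they are known well enough. For the first task, one average of $O(k)$ fresh samples makes constant-factor progress in expectation, and we can afford $O(\log N)$ such steps. For the second, we set aside $O(k\log N)$ samples and use them to estimate $\|x-z\|_2$ after every step. These samples are reused, but they only answer $O(\log N)$ yes/no questions. A union bound over the $N^{O(1)}$ possible sequences of answers handles the dependence.

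Most of these ingredients have appeared before. Lowering a threshold so that no false coordinate is ever selected is the idea of \cite{IK}. The median of averages is classical, and is the estimator used in \cite{NSW}. The closest work is that of Cheraghchi and Lyu \cite{CL}. Their outer loop already alternates refitting with searching, reads fresh samples from a list drawn in advance, and bounds the total search cost by the geometric series above. (Their factor $\log k$ comes from searching in sublinear time, which we do not attempt.) They refit and measure the residual by least squares, analyzed with matrix Chernoff bounds, and succeed with probability $9/10$. Refitting on fresh batches is in the spirit of the golfing scheme \cite{Gro,CP}, and the union bound over answers is the description length argument for reusing a holdout set \cite{DFH,BH}. Our contribution is to combine these two devices in place of least squares. This makes the proof elementary and gives the polynomially small failure probability of \cite{IK}.

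\paragraph{Organization} Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:est} defines the two estimators. The algorithm appears in Section~\ref{sec:alg}. Section~\ref{sec:good} shows that a run is good with high probability and establishes the invariants of good runs. Section~\ref{sec:main} bounds the length of a good run and concludes the proof.

\section{Preliminaries}\label{sec:prelim}

Signals are indexed by $\Z_n^d$, where $n\ge2$ is a power of two and $N=n^d$. With $\omega=e^{2\pi\sqrt{-1}/n}$, the transform and its inverse are
\[
\hat x_f=\frac1{\sqrt N}\sum_{i\in\Z_n^d}\omega^{-i^Tf}x_i,\qquad x_i=\frac1{\sqrt N}\sum_{f\in\Z_n^d}\omega^{i^Tf}\hat x_f,
\]
and $\|\hat x\|_2=\|x\|_2$. For a set $L$ of indices, $\bar L$ is its complement, and $v_L$ is the vector that agrees with $v$ on $L$ and vanishes elsewhere. For an integer $s\ge1$ we use the norm
\[
\|v\|_{(s)}=\max_{|J|\le s}\|v_J\|_2,\qquad\text{which satisfies}\qquad\|v\|_{(s)}\le\min\{\|v\|_2,\sqrt s\,\|v\|_\infty\}.
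\]
Running time counts arithmetic operations. Like \cite{IK}, we treat rounding errors as negligible.

The signal $x$, the integer $k\ge1$ and the accuracy $\e\in(0,1]$ are fixed. As in \cite{IK}, the algorithm is given $\mu>0$ and $R^*$ such that
\begin{equation}\label{eq:assume}
\err_k^2(x)\le k\mu^2=O(\err_k^2(x)),\qquad\|x\|_\infty/\mu\le R^*\le N^{O(1)}.
\end{equation}
We may assume $k/\e<N$, since otherwise we can afford to read all of $\hat x$. Put
\[
\lambda=\sqrt\e\,\mu,\qquad s=\lceil2k/\e\rceil,\qquad\sigma=\sqrt s\,\lambda,\qquad S=\{i:|x_i|>\lambda\}.
\]
The set $S$ is used only in the analysis. Separating the $k$ largest coordinates from the rest gives
\begin{equation}\label{eq:mass}
\sum_i\min\{|x_i|^2,\lambda^2\}\le k\lambda^2+k\mu^2\le\sigma^2,\qquad\text{and hence}\qquad|S|\le s,\quad\|x_{\bar S}\|_2\le\sigma .
\end{equation}
Finally, let $T=\lceil C\log_2N\rceil$ for a sufficiently large constant $C$. Since $\|x\|_2/\lambda\le R^*N$, we have $\|x\|_2\le3^T\lambda$.

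\section{Estimator construction and properties}\label{sec:est}

Fix $y\in\C^N$. For a uniformly random frequency $f\in\Z_n^d$, consider the vector $Y$ with entries $Y_i=\sqrt N\,\hat y_f\,\omega^{i^Tf}$. The inversion formula says that $\E Y_i=y_i$, and Parseval's identity says that $\E|Y_i|^2=\|y\|_2^2$. Let $\Avg_m(y)$ be the average of $m$ independent copies of $Y$. Then
\begin{equation}\label{eq:var}
\E\,|\Avg_m(y)_i-y_i|^2\le\|y\|_2^2/m\qquad\text{for every }i.
\end{equation}

For an integer $r\ge1$ and a real $b\ge1$, let $\Med_{r,b}(y)$ be the coordinatewise median of $r$ independent copies of $\Avg_{\lfloor b\rfloor}(y)$, taken separately for real and imaginary parts. For $0<b<1$, let $\Med_{r,b}(y)=0$. In both cases at most $rb$ frequencies are used. We call this estimate \emph{accurate} if
\[
\|\Med_{r,b}(y)-y\|_\infty\le8\|y\|_2/\sqrt b .
\]

\begin{lemma}\label{lm:median}
For fixed $y$, the estimate $\Med_{r,b}(y)$ is accurate with probability at least $1-N2^{-r}$.
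\end{lemma}
\begin{proof}
For $b<1$ this follows from $\|y\|_\infty\le\|y\|_2$. Otherwise let $m=\lfloor b\rfloor\ge b/2$ and fix $i$. By \eqref{eq:var} and Markov's inequality, each copy misses $y_i$ by more than $4\|y\|_2/\sqrt m$ with probability at most $1/16$. The probability that at least half of the copies do so is at most $2^r16^{-r/2}=2^{-r}$. If fewer than half do, the real and imaginary parts of the median each have error at most $4\|y\|_2/\sqrt m$. The total error is then at most $4\sqrt2\,\|y\|_2/\sqrt m\le8\|y\|_2/\sqrt b$. Now take a union bound over $i$.
\end{proof}

We will apply these estimators to residuals $y=x-z$ with $z$ known. Since $\hat y_f=\hat x_f-\hat z_f$, each frequency costs one sample of $\hat x$. Computing $\Avg_m(x-z)$ takes one FFT and one inverse FFT, and $O(m+N\log N)$ time in all.

\section{The algorithm}\label{sec:alg}

Let $B=256s$ and $M=5000T$; we have not tried to optimize constants. Before it starts, the algorithm draws two lists of independent uniform frequencies and samples $\hat x$ at all of them.
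\begin{itemize}
\item The \emph{fresh list} has $2MB$ entries. They are consumed in order, and none is used twice.
\item The \emph{test list} has $(M+T)B$ entries. Every execution of line~\ref{l:rho} uses the whole list, split into the same $M+T$ groups.
\end{itemize}
An iteration of the outer loop of Algorithm~\ref{alg:main} is a \emph{stage}, and an iteration of the inner loop is a \emph{round}. The algorithm gives up if it needs more than $M$ rounds in total.

\begin{algorithm}[H]
\caption{Sparse recovery from uniform Fourier samples}\label{alg:main}
\begin{algorithmic}[1]
\State $z\gets0$, \ $L\gets\emptyset$
\For{$\nu=3^T\lambda,\ 3^{T-1}\lambda,\ \dots,\ \lambda$}
  \State $b\gets0$
  \Repeat
    \State $z\gets z+\Avg_B(x-z)_L$\label{l:avg}\Comment{fresh list: refit the values on $L$}
    \State $\rho\gets2\|\Med_{M+T,B}(x-z)\|_{(s)}+2\sigma$\label{l:rho}\Comment{test list: bound $\|x-z\|_2$}
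    \State $b\gets b+B/T$
  \Until{$8\rho\le\nu\sqrt b$}\label{l:test}
  \State $w\gets z+\Med_{T,b}(x-z)$\label{l:w}\Comment{fresh list: estimate $x$ to within $\nu$}
  \State $L\gets\{i:|w_i|>2\nu\}$
\EndFor
\State \textbf{return} $\chi=w_L$
\end{algorithmic}
\end{algorithm}

The set $L$ holds the coordinates found so far. Each round spends $B$ fresh samples on improving their values, and saves another $B$ for line~\ref{l:w}. The stage ends as soon as the savings suffice to estimate the residual to within $\nu$. A stage of $u$ rounds thus consumes at most $uB+Tb=2uB$ fresh samples, so the fresh list never runs out.

\section{Good runs and main technical lemmas}\label{sec:good}

If $y$ is the residual at the start of the $j$th round of the run, let
\[
\xi_j=\|(\Avg_B(y)-y)_S\|_2^2\,/\,\|y\|_2^2
\]
be the relative error on $S$ of the average computed in line~\ref{l:avg}. Set $\xi_j=0$ if $y=0$ or if there is no $j$th round.

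\begin{definition}
A run is \emph{good} if all of its estimates $\Med$ are accurate and $\prod_{j=1}^M(1+8\xi_j)\le2^M$.
\end{definition}

\begin{lemma}\label{lm:good}
A run is good with probability at least $1-(T+3)N2^{-T}$.
\end{lemma}
\begin{proof}
We start with the fresh list. The test list and the fresh frequencies consumed so far determine the state of the algorithm. Conditioned on them, the remaining frequencies are still independent and uniform. By Lemma~\ref{lm:median}, each of the at most $T+1$ estimates in line~\ref{l:w} is therefore inaccurate with probability at most $N2^{-T}$. Likewise, by \eqref{eq:var}, the expectation of $\xi_j$ given the past is at most $|S|/B\le1/256$. So the product has expectation at most $(33/32)^M$, and it exceeds $2^M$ with probability at most $(33/64)^M\le2^{-T}$.

For line~\ref{l:rho}, fix the fresh list instead. The test list affects the run only through the outcomes of the comparisons in line~\ref{l:test}. The residual tested in round $j$ is thus determined by the first $j-1$ outcomes. There are fewer than $2^M$ binary strings of length less than $M$, so all tested residuals belong to a family of fewer than $2^M$ vectors that does not depend on the test list. By Lemma~\ref{lm:median}, the test list gives accurate estimates for the whole family, except with probability $2^M\cdot N2^{-(M+T)}=N2^{-T}$.
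\end{proof}

The rest of the analysis is deterministic. We measure progress by
\[
\Phi=\|x-z\|_2^2+\sigma^2 .
\]

\begin{lemma}\label{lm:inv}
In a good run, the following hold in the stage with threshold $\nu$.
\begin{enumerate}
\item Throughout the inner loop, $\supp z\subseteq L$ and $\{i:|x_i|>9\nu\}\subseteq L\subseteq\{i:|x_i|>3\nu\}\subseteq S$.
\item Line~\ref{l:rho} gives $\|x-z\|_2\le\rho\le4\sqrt\Phi$.
\item Line~\ref{l:w} gives $\|w-x\|_\infty\le\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim 1 holds in the first stage, where $L=\emptyset$, $z=0$ and $\|x\|_\infty\le\nu$. We show that claim 1 implies claims 2 and 3 in the same stage, and claim 1 in the next.

Let $y=x-z$, and let $h$ be its estimate in line~\ref{l:rho}. Accuracy gives $\|h-y\|_{(s)}\le\sqrt s\cdot8\|y\|_2/\sqrt B=\frac12\|y\|_2$. Since $y_{\bar S}=x_{\bar S}$, \eqref{eq:mass} yields
\[
\|y\|_2\le\|y\|_{(s)}+\sigma\le\|h\|_{(s)}+\tfrac12\|y\|_2+\sigma,
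\]
that is, $\|y\|_2\le\rho$. In the other direction, $\|h\|_{(s)}\le\frac32\|y\|_2$, so $\rho\le3\|y\|_2+2\sigma\le4\sqrt\Phi$ by Cauchy--Schwarz.

When the inner loop ends, accuracy and claim 2 give $\|w-x\|_\infty\le8\rho/\sqrt b\le\nu$. Hence the new set $L$ contains $\{i:|x_i|>3\nu\}$ and is contained in $\{i:|x_i|>\nu\}$. In particular it contains the old set $L$, and with it $\supp z$. Line~\ref{l:avg} changes $z$ only on $L$, so claim 1 holds in the next stage, whose threshold is $\nu/3$.
\end{proof}

By claim 1, an exact fit on $L$ in the stage with threshold $\nu$ would bring $\Phi$ down to at most
\[
\Phi_\nu^*=\sigma^2+\sum_{i:\,|x_i|\le9\nu}|x_i|^2 .
\]
The next lemma is the geometric series from the introduction.

\begin{lemma}\label{lm:sum}
Summing over the thresholds $\nu=\lambda,3\lambda,\dots,3^T\lambda$, we have $\sum_\nu\Phi^*_\nu/\nu^2\le93s$.
\end{lemma}
\begin{proof}
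The terms $\sigma^2/\nu^2$ add up to at most $\frac98s$. For a fixed $i$, the terms $|x_i|^2/\nu^2$ with $9\nu\ge|x_i|$ form a geometric series with ratio $1/9$. Its largest term is at most $\min\{|x_i|^2/\lambda^2,81\}\le81\min\{|x_i|^2,\lambda^2\}/\lambda^2$. By \eqref{eq:mass}, the total is at most $\frac98(s+81s)\le93s$.
\end{proof}

\section{Main result}\label{sec:main}

It remains to show that the algorithm does not give up. A stage can last long only if $\Phi$ is much larger than $\Phi^*_\nu$, and in that case refitting shrinks $\Phi$.

\begin{lemma}\label{lm:rounds}
A good run finishes in fewer than $M$ rounds.
\end{lemma}
\begin{proof}
Call the $u$th round of the stage with threshold $\nu$ \emph{late} if $u-1\ge32T\Phi^*_\nu/(s\nu^2)$. By Lemma~\ref{lm:sum}, at most $T+1+32\cdot93\,T\le3000T$ rounds of the run are not late. A late round has $u\ge2$, so it directly follows a failed comparison with $b=(u-1)B/T$. By claim 2 of Lemma~\ref{lm:inv}, at its start
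\[
\Phi\ge\frac{\rho^2}{16}>\frac{\nu^2b}{1024}=\frac{(u-1)s\nu^2}{4T}\ge8\Phi^*_\nu .
\]

Now consider the $j$th round of the run. Since $\supp z\subseteq L\subseteq S$, line~\ref{l:avg} replaces the residual $y$ by $x_{\bar L}+(y-\Avg_B(y))_L$, and replaces $\Phi$ by a value
\[
\Phi'\le\sigma^2+\|x_{\bar L}\|_2^2+\xi_j\|y\|_2^2\le\min\{\Phi,\Phi^*_\nu\}+\xi_j\Phi .
\]
Thus $\Phi'\le(1+8\xi_j)\Phi$ in every round, and $\Phi'\le\frac18(1+8\xi_j)\Phi$ in a late round. No other line changes $\Phi$, and initially $\Phi\le9^T\lambda^2+\sigma^2\le9^T\sigma^2$. After $M=5000T$ rounds, at least $2000T$ of them late, we would have
\[
\sigma^2\le\Phi\le9^T\sigma^2\cdot2^{5000T}\cdot8^{-2000T}<\sigma^2,
\]
which is impossible.
\end{proof}

\begin{theorem}\label{thm:main}
Under assumption \eqref{eq:assume}, with probability $1-N^{-\Omega(C)}$, Algorithm~\ref{alg:main} returns a vector $\chi$ such that
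\[
\|x-\chi\|_2\le(1+O(\e))\err_k(x)\qquad\text{and}\qquad\|x-\chi\|_\infty\le3\sqrt\e\,\mu .
\]
It takes $O(\frac1\e k\log N)$ non-adaptive samples of $\hat x$ and runs in time $O(N\log^3N)$. The implied constants do not depend on $d$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lm:good}, the run is good with probability $1-N^{-\Omega(C)}$. By Lemmas~\ref{lm:rounds} and~\ref{lm:inv}, it then completes the last stage with $\|w-x\|_\infty\le\lambda$ and $L=\{i:|w_i|>2\lambda\}$. For $i\in L$ we have $|x_i-\chi_i|\le\lambda<|x_i|$. For $i\notin L$ we have $|x_i-\chi_i|=|x_i|\le3\lambda$. So $|x_i-\chi_i|\le\min\{3\lambda,|x_i|\}$ for all $i$. Using the first bound on the $k$ largest coordinates and the second on the others,
\[
\|x-\chi\|_2^2\le9\e k\mu^2+\err_k^2(x)=(1+O(\e))\err_k^2(x).
\]

The two lists are drawn in advance and contain $(3M+T)B=O(\frac1\e k\log N)$ frequencies. The algorithm computes $O(T^2)$ averages. Each uses $O(s)=O(N)$ frequencies and so takes $O(N\log N)$ time. The medians and the norms $\|\cdot\|_{(s)}$ take $O(NT^2)$ time in total by linear-time selection. The running time is therefore $O(N\log^3N)$.
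\end{proof}

\begin{remark}
The proof of correctness uses the Fourier transform only through \eqref{eq:var}. The sample bound and the error guarantees therefore hold for every unitary matrix whose entries have modulus $1/\sqrt N$. This includes the Fourier transform of any finite abelian group.
\end{remark}

\begin{thebibliography}{DIPW10}\small

\bibitem[BH15]{BH} A.~Blum and M.~Hardt. The Ladder: a reliable leaderboard for machine learning competitions. \emph{ICML}, 2015.

\bibitem[BIK26]{BIK} W.~Burstein, A.~Iosevich, and B.~Krause. Fourier ratio and restricted isometry via entropic descent. arXiv:2609.22568, 2026.

\bibitem[CL26]{CL} M.~Cheraghchi and J.~Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334, 2026.

\bibitem[CP11]{CP} E.~Cand\`es and Y.~Plan. A probabilistic and RIPless theory of compressed sensing. \emph{IEEE Trans. Inform. Theory}, 57(11), 2011.

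\bibitem[CT06]{CT} E.~Cand\`es and T.~Tao. Near-optimal signal recovery from random projections: universal encoding strategies? \emph{IEEE Trans. Inform. Theory}, 52(12), 2006.

\bibitem[DFH$^+$15]{DFH} C.~Dwork, V.~Feldman, M.~Hardt, T.~Pitassi, O.~Reingold, and A.~Roth. Generalization in adaptive data analysis and holdout reuse. \emph{NIPS}, 2015. arXiv:1506.02629.

\bibitem[DIPW10]{DIPW} K.~Do~Ba, P.~Indyk, E.~Price, and D.~Woodruff. Lower bounds for sparse recovery. \emph{SODA}, 2010.

\bibitem[GMS05]{GMS} A.~Gilbert, S.~Muthukrishnan, and M.~Strauss. Improved time bounds for near-optimal sparse Fourier representations. \emph{SPIE Wavelets XI}, 2005.

\bibitem[Gro11]{Gro} D.~Gross. Recovering low-rank matrices from few coefficients in any basis. \emph{IEEE Trans. Inform. Theory}, 57(3), 2011.

\bibitem[HIKP12]{HIKP} H.~Hassanieh, P.~Indyk, D.~Katabi, and E.~Price. Nearly optimal sparse Fourier transform. \emph{STOC}, 2012.

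\bibitem[IK14]{IK} P.~Indyk and M.~Kapralov. Sample-optimal Fourier sampling in any constant dimension -- Part I. arXiv:1403.5804. Conference version in \emph{FOCS}, 2014.

\bibitem[Kap16]{K16} M.~Kapralov. Sparse Fourier transform in any constant dimension with nearly-optimal sample complexity in sublinear time. \emph{STOC}, 2016.

\bibitem[Kap17]{K17} M.~Kapralov. Sample efficient estimation and recovery in sparse FFT via isolation on average. \emph{FOCS}, 2017.

\bibitem[NSW19]{NSW} V.~Nakos, Z.~Song, and Z.~Wang. (Nearly) sample-optimal sparse Fourier transform in any dimension; RIPless and filterless. \emph{FOCS}, 2019. arXiv:1909.11123.

\bibitem[RV08]{RV} M.~Rudelson and R.~Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.}, 61(8), 2008.

\end{thebibliography}
\end{document}
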